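# Vector-valued concentration via hypercontractivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Poincaré inequalities for functions with values in a Banach space are usually derived from independence, from rotation invariance, or from a link between the target and Hilbert space. This paper shows that a scalar logarithmic Sobolev inequality is enough whenever the target has the UMD property. Every sufficiently hypercontractive Markov operator strictly contracts centered UMD-valued functions, with bounds that do not depend on the state space. As a consequence, the dimension-free inequality of Enflo type that Naor & Schechtman proved on the discrete cube holds for every reversible chain with a log-Sobolev inequality. The proof constructs an interactive communication protocol along which two hypercontractive random variables behave as if they were independent.

## 1. Motivation

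A vector-valued Poincaré inequality bounds the fluctuations of a Banach-valued function by its local increments. Such inequalities give concentration for nonlinear random vectors, and they are the basic obstruction to embedding a metric space in a Banach space. They are well understood for Gaussian measures and for the uniform measure on the cube. Much less is known for dependent models.

For real-valued functions, the Poincaré inequality says that a Markov semigroup $(P_t)$ contracts centered functions in $L_2$. For a Banach space $\mathcal B$, the key step is to prove the same contraction in $L_2(\mathcal B)$. This leads to a transference problem:

> Which scalar functional inequalities force contraction in $L_2(\mathcal B)$, at a rate that does not depend on the state space?

A spectral gap suffices when $\mathcal B$ is obtained from Hilbert space by interpolation. For general uniformly convex spaces, the question is raised in [Pis10, MN14]. To our knowledge, even for the smaller class of UMD spaces, no scalar inequality short of uniform mixing was known to suffice.

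This paper settles the problem for log-Sobolev inequalities and UMD targets. The semigroup need not have product structure or a curvature bound. The following special case gives the flavor. We write $\sigma^i$ for the point $\sigma\in\{\pm1\}^n$ with its $i$th sign flipped.

**Theorem 1.1 (Spin systems: Enflo inequality).** *Let $\mu$ be a probability measure with full support on $\{\pm1\}^n$. Assume that*
$$\operatorname{Ent}_\mu(h^2)\le \mathsf c\sum_{i=1}^n\mathbb E_\mu\big(h(\sigma)-h(\sigma^i)\big)^2\quad\text{for all real functions }h.$$
*Let $\mathcal B$ be a UMD space of type $p\in(1,2]$. Then every $f:\{\pm1\}^n\to\mathcal B$ satisfies*
$$\mathbb E_\mu\|f-\mathbb E_\mu f\|^p\le C\,\mathsf c\sum_{i=1}^n\mathbb E_\mu\|f(\sigma)-f(\sigma^i)\|^p .$$
*The constant $C$ depends only on $\mathcal B$ and $p$.*

Theorem 1.1 follows from an abstract decorrelation inequality (Theorem 3.1); see Section 6.2. For the uniform measure, it recovers the theorem of Naor & Schechtman [NS02], and linear functions show that type $p$ is necessary. It also applies to high-temperature Ising and Sherrington–Kirkpatrick models, which satisfy the hypothesis with $\mathsf c$ independent of $n$ [BB19].

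**Remark 1.2 (Scope).** For Lebesgue spaces and Schatten classes, conclusions of this kind already follow from interpolation. The new point is that the UMD property alone suffices. We do not decide whether a spectral gap can replace the log-Sobolev inequality. For uniformly convex spaces without UMD, our result loses a triple logarithm (Theorem 3.5).

## 2. Semigroups and Banach spaces: Foundations

This section collects the definitions and the standard facts that we use.

### 2.1. Notation

Banach spaces are real and nonzero. For a random vector $\xi$, we write $\|\xi\|_p=(\mathbb E\|\xi\|^p)^{1/p}$. The vector is *centered* if $\mathbb E\xi=0$, and it is *simple* if it takes finitely many values. The symbols $\varepsilon_j$ denote independent uniform signs. Relative entropy is $D(\cdot\,\|\,\cdot)$, mutual information is $I(\cdot\,;\cdot)$, and $\operatorname{Ent}(h)=\mathbb E\,h\log h-\mathbb Eh\log\mathbb Eh$.

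### 2.2. Log-Sobolev inequalities and hypercontractivity

Let $(X_t)_{t\ge0}$ be a stationary reversible Markov process with invariant measure $\mu$, semigroup $(P_t)$, and Dirichlet form $\mathcal E$. It satisfies a *log-Sobolev inequality* with constant $\mathsf c$ if
$$\operatorname{Ent}_\mu(h^2)\le 2\mathsf c\,\mathcal E(h)\quad\text{for all real }h\text{ in the domain of }\mathcal E. \tag{2.1}$$
A pair $(X,Y)$ of random variables is *$\eta$-hypercontractive*, where $0<\eta\le1$, if
$$\mathbb E[\varphi(X)\psi(Y)]\le\|\varphi(X)\|_{1+\eta}\,\|\psi(Y)\|_{1+\eta}\quad\text{for all }\varphi,\psi\ge0. \tag{2.2}$$

**Fact 2.1 (Gross).** *Under (2.1), the pair $(X_0,X_t)$ is $\mathrm e^{-t/\mathsf c}$-hypercontractive.*

Indeed, $P_{t/2}$ is a contraction from $L_{1+\eta}$ to $L_2$ when $\eta=\mathrm e^{-t/\mathsf c}$; see [Gro75, DS96, BGL14]. Apply the Cauchy–Schwarz inequality to $\mathbb E_\mu[P_{t/2}\varphi\cdot P_{t/2}\psi]$.

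### 2.3. UMD, type, and cotype

A space $\mathcal B$ has the *UMD property* with constant $\beta$ if
$$\Big\|\sum_n s_nd_n\Big\|_2\le\beta\,\Big\|\sum_n d_n\Big\|_2 \tag{2.3}$$
for all finite martingale difference sequences $(d_n)$ in $\mathcal B$ and all deterministic signs $s_n$. By convexity, (2.3) also holds for $s_n\in[-1,1]$.

We use three standard facts [HNVW]. First, (2.3) holds in $L_p$ for $1<p<\infty$, with a constant $\beta_p$. Second, the dual $\mathcal B^*$ is UMD with the same constant $\beta$. Third, UMD spaces have finite cotype. We therefore fix $q\in[2,\infty)$ and $\kappa\ge1$ such that
$$\Big(\sum_j\|x_j\|^q\Big)^{1/q}\le\kappa\,\Big\|\sum_j\varepsilon_jx_j\Big\|_2\quad\text{in both }\mathcal B\text{ and }\mathcal B^*. \tag{2.4}$$

The space has *type $p$* if $\|\sum_j\varepsilon_jx_j\|_p\le T(\sum_j\|x_j\|^p)^{1/p}$ for some constant $T$. In a UMD space of type $p$, we can insert random signs to see that martingale differences obey
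$$\Big\|\sum_nd_n\Big\|_p\le\tau\Big(\sum_n\|d_n\|_p^p\Big)^{1/p}\quad\text{where }\tau=\beta_pT. \tag{2.5}$$

## 3. Vector-valued concentration: Main results

We state the results here. The proofs occupy Sections 4–7.

### 3.1. Decorrelation

**Theorem 3.1 (Hypercontractive pairs: Decorrelation).** *Let $(X,Y)$ be $\eta$-hypercontractive, and let $\mathcal B$ be a UMD space with constants $\beta,q,\kappa$. For all centered, square-integrable random vectors $f(X)\in\mathcal B$ and $g(Y)\in\mathcal B^*$,*
$$\big|\mathbb E\langle f(X),g(Y)\rangle\big|\le6\,\kappa\beta^3\,\eta^{1/q}\,\|f(X)\|_2\,\|g(Y)\|_2 .$$

We prove this theorem in Section 5.

### 3.2. Exponential ergodicity

**Corollary 3.2 (Log-Sobolev inequality: Ergodicity).** *Assume (2.1), and let $\mathcal B$ be a UMD space. For all $f\in L_2(\mu;\mathcal B)$ and $t\ge0$,*
$$\|P_tf-\mathbb E_\mu f\|_2\le12\,\kappa\beta^3\,\mathrm e^{-t/(q\mathsf c)}\,\|f-\mathbb E_\mu f\|_2 .$$
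*For each $1<p<\infty$, there is a constant $K=K(\mathcal B,p)$ such that*
$$\|P_tf-\mathbb E_\mu f\|_p\le\tfrac12\|f-\mathbb E_\mu f\|_p\quad\text{when }t\ge K\mathsf c. \tag{3.1}$$

The details appear in Section 6.1.

Some condition on the target is needed. On the uniform cube, take $f(\sigma)=\delta_\sigma\in\ell_1(\{\pm1\}^n)$. For fixed $t$, both $\|P_tf-\mathbb Ef\|$ and $\|f-\mathbb Ef\|$ tend to $2$ as $n\to\infty$.

### 3.3. Poincaré inequalities

**Corollary 3.3 (Finite chains: Enflo inequality).** *Consider a finite reversible chain with transition rates $Q$ that satisfies (2.1). If $\mathcal B$ is UMD and has type $p\in(1,2]$, then every $\mathcal B$-valued function $f$ satisfies*
$$\mathbb E_\mu\|f-\mathbb E_\mu f\|^p\le C(\mathcal B,p)\,\mathsf c\sum_{x\ne y}\mu(x)Q(x,y)\,\|f(x)-f(y)\|^p .$$

**Corollary 3.4 (Euclidean space: Maurey–Pisier inequality).** *Let $\mu$ be a probability measure on $\mathbb R^n$ with $\operatorname{Ent}_\mu(h^2)\le2\mathsf c\,\mathbb E_\mu|\nabla h|^2$ for all $h\in C_c^\infty$. Let $\mathcal B$ be a UMD space of type $2$, and let $f:\mathbb R^n\to\mathcal B$ be $C^1$ and $L$-Lipschitz. With independent standard normal variables $\gamma_i$, define*
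$$v_f=\mathbb E_\mu\mathbb E_\gamma\Big\|\sum_{i=1}^n\gamma_i\,\partial_if\Big\|^2 .$$
*Then $\mathbb E_\mu\|f-\mathbb E_\mu f\|^2\le C\mathsf c\,v_f$, where $C=C(\mathcal B)$. Furthermore,*
$$\mu\big\{\|f-\mathbb E_\mu f\|\ge\sqrt{C\mathsf c\,v_f}+t\big\}\le\mathrm e^{-t^2/(2\mathsf cL^2)}\quad\text{for all }t\ge0.$$

See Section 6.2 for both proofs. By the log-Sobolev theorem of [OAI26], Corollary 3.4 covers every centered log-concave density whose linear marginals are subgaussian at scale $a$, with $\mathsf c=O(a^2)$.

### 3.4. Uniformly convex targets

**Theorem 3.5 (Uniformly convex spaces: Ergodicity).** *Let $\mathcal B$ be uniformly convex. Consider a reversible chain on a finite set $\Omega$ that satisfies (2.1). Then every $f:\Omega\to\mathcal B$ satisfies*
$$\|P_tf-\mathbb E_\mu f\|_2\le\tfrac12\|f-\mathbb E_\mu f\|_2\quad\text{when }t\ge C(\mathcal B)\,\mathsf c\,\log\log\log(100|\Omega|).$$

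Section 7 contains the proof. We do not know whether the triple logarithm is necessary.

### 3.5. History

Maurey and Pisier proved a Poincaré inequality for the Gaussian measure that holds in every Banach space. Pisier also obtained a version on the cube with an extra factor of $\log n$ [Pis86]. Naor & Schechtman [NS02] removed the logarithm for UMD targets. Ivanisvili, van Handel & Volberg [IHV20] proved Enflo's inequality for every space of type $p$. On the cube, contraction in $L_2(\mathcal B)$ follows from Pisier's $K$-convexity theorem [Pis82]. These results allow more targets than ours do, but they depend on rotation invariance or on independent coordinates.

A second line of work treats general chains and restricts the target. A scalar spectral gap transfers to $L_p$ [Mat97], to spaces whose unit ball embeds uniformly in Hilbert space [Oza04], and to subquotients of interpolation spaces with a Hilbert endpoint [Pis10]. Rubio de Francia [RdF86] asked whether every UMD space is such an interpolation space. Our argument does not depend on the answer.

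For a general chain and a general UMD space, the best earlier bound that we know comes from the uniform mixing time. It gives contraction at time $O(\mathsf c\log\log(1/\min\mu))$ [DS96], which costs a factor of $\log n$ for a typical spin system on $n$ sites. Corollary 3.2 removes this factor.

Several ingredients of the proof are known.

- The entropic form of hypercontractivity goes back to [AG76, CC09].
- Comparisons between the information that a message carries about its speaker and about its listener appear in [LCV17, HLPS19].
- Information is used as a scale parameter in recent proofs of the majorizing measure theorem [Liu25, Zad26].
- The first step of Lemma 4.1 is the usual comparison of tangent martingales [McC89], and Lemma 4.2 follows Burkholder's method [Bur01].
- Lemma 6.1 is the forward–backward martingale argument of [NPSS06].

The greedy protocol of Section 5, and its use to control martingale transforms, appear to be new.

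## 4. Split martingales: Properties and proofs

This section contains all the Banach space geometry that Theorem 3.1 requires. Fix an integer $k\ge1$, and set
$$\delta=\kappa\beta^2k^{-1/q}.$$

### 4.1. Random splitting

Consider a finite filtration $(\mathcal F_n)$ on a finite probability space, together with $\mathcal F_n$-measurable variables $\xi_n\in\mathcal B$ and $c_n\in\{0,1\}$. Assume that

- $\mathbb E[\xi_n\,|\,\mathcal F_{n-1}]=0$;
- the coin $c_n$ is independent of $(\mathcal F_{n-1},\xi_n)$, and $\mathbb P\{c_n=1\}=1/(k+1)$.

Later increments may depend on earlier coins. We call the pair
$$A=\sum_nc_n\xi_n\qquad\text{and}\qquad B=\sum_n(1-c_n)\xi_n$$
a *split martingale*.

**Lemma 4.1 (Thinning).** *Every split martingale satisfies $\|A\|_2\le\delta\|B\|_2$.*

*Proof.* Draw uniform colors $j_n\in\{1,\dots,k\}$, independent of each other and of everything else. Define
$$B_j=\sum_n(1-c_n)\mathbf 1\{j_n=j\}\,\xi_n .$$
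The vectors $B_1,\dots,B_k$ are identically distributed.

First, we compare $A$ with $B_1$. Put $c_n'=(1-c_n)\mathbf 1\{j_n=1\}$. The pair $(c_n,c_n')$ is independent of $\mathcal F_{n-1}$, of $\xi_n$, and of the earlier colors, taken together. It equals $(1,0)$ and $(0,1)$ with the same probability $1/(k+1)$. Set
$$u_n=(c_n+c_n')\xi_n\qquad\text{and}\qquad v_n=(c_n-c_n')\xi_n .$$
At stage $n$, reveal $(\xi_n,c_n+c_n')$ first, and then reveal $j_n$ and the rest of $\mathcal F_n$. In this filtration, $u_1,v_1,u_2,v_2,\dots$ is a martingale difference sequence. Since $2A=\sum_n(u_n+v_n)$ and $2B_1=\sum_n(u_n-v_n)$, the UMD property gives $\|A\|_2\le\beta\|B_1\|_2$.

Next, observe that $\sum_j\varepsilon_jB_j=\sum_n\varepsilon_{j_n}(1-c_n)\xi_n$. Conditional on the colors and the signs, this vector is a transform of the martingale $B$. Hölder's inequality, (2.4), and (2.3) yield
$$k\|B_1\|_2^2=\mathbb E\sum_j\|B_j\|^2\le k^{1-2/q}\kappa^2\,\mathbb E\Big\|\sum_j\varepsilon_jB_j\Big\|^2\le k^{1-2/q}\kappa^2\beta^2\|B\|_2^2 .$$
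Combine the two estimates. ∎

### 4.2. A Burkholder function

**Lemma 4.2 (Score function).** *There is a function $U:\mathcal B\times\mathcal B\to\mathbb R$ such that*
$$\|a\|^2-2\delta^2\|b\|^2\le U(a,b)\le2(\|a\|+\delta\|b\|)^2 \tag{4.1}$$
*and, for every simple centered random vector $\xi$,*
$$\mathbb E\,U(a+\xi,b)-U(a,b)\le k\,\big[U(a,b)-\mathbb E\,U(a,b+\xi)\big]. \tag{4.2}$$

*Proof.* Taking the supremum over all split martingales, define
$$U(a,b)=\sup\big\{\|a+A\|_2^2-2\delta^2\|b+B\|_2^2\big\}.$$
The zero martingale gives the lower bound in (4.1). Lemma 4.1 implies that
$$\|a+A\|_2\le\|a\|+\delta\|b\|+\delta\|b+B\|_2 .$$
Square this relation to obtain the upper bound.

For (4.2), form a split martingale whose first increment is $\xi$. After each of the finitely many outcomes of $\xi$ and the first coin, continue with a split martingale that is nearly optimal at the point reached. Pad these continuations with zeros so that they have equal length. It follows that
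$$U(a,b)\ge\frac1{k+1}\,\mathbb E\,U(a+\xi,b)+\frac k{k+1}\,\mathbb E\,U(a,b+\xi).$$
Rearrange to reach (4.2). ∎

The same construction in $\mathcal B^*$ produces a function $U^*$ with the same constants.

## 5. From hypercontractivity to decorrelation

This section establishes Theorem 3.1.

### 5.1. Overview

One player holds $X$, and another holds $Y$. They take turns broadcasting messages. Given the transcript, the conditional means of $f(X)$ and $g(Y)$ are martingales. If $X$ and $Y$ were independent, each martingale would move only when its owner speaks. Our task is to show that the increments received while listening have a small sum.

Each player chooses the message that lowers her score the most, after paying a price for the information it reveals. The price halves at every turn. Once she has spoken, no further message is worth its price to her. In particular, she would not profit from *simulating the next message of the other player*. Hypercontractivity makes these simulations cheap on average, so they must have little effect on her score. Inequality (4.2) transfers this conclusion to the messages she actually hears.

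### 5.2. Setup

By approximation, we may assume that $f(X)$ and $g(Y)$ are simple and centered, with $\|f(X)\|_2=\|g(Y)\|_2=1$. Property (2.2) passes to functions of $X$ and of $Y$. Thus, we may also assume that $X$ and $Y$ take finitely many values. Let $H$ be the logarithm of the number of values of $X$.

A *conversation* is a sequence $W_1,W_2,\dots$ of finitely valued random variables, with transcripts $Z_n=(W_1,\dots,W_n)$. For odd $n$, the message $W_n$ is generated from $(X,Z_{n-1})$ and fresh randomness. In this case, $X$ is the speaker and $Y$ is the listener. For even $n$, the roles are exchanged. Define
$$I_n=I(W_n;\text{speaker}\mid Z_{n-1})\qquad\text{and}\qquad J_n=I(W_n;\text{listener}\mid Z_{n-1}).$$

Introduce the martingales $f_n=\mathbb E[f(X)\,|\,Z_n]$ and $g_n=\mathbb E[g(Y)\,|\,Z_n]$. They start at zero, and we write $\Delta f_n$ and $\Delta g_n$ for their increments. Separate the increments that are heard from those that are spoken:
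$$a_n=\sum_{i\le n\text{ even}}\Delta f_i,\qquad b_n=\sum_{i\le n\text{ odd}}\Delta f_i,\qquad a_n^*=\sum_{i\le n\text{ odd}}\Delta g_i,\qquad b_n^*=\sum_{i\le n\text{ even}}\Delta g_i .$$

### 5.3. An information inequality

**Lemma 5.1 (Messages reveal little about the listener).** *For every conversation and all weights $\lambda_1\ge\dots\ge\lambda_N\ge0$,*
$$\sum_{n=1}^N\lambda_nJ_n\le\eta\sum_{n=1}^N\lambda_nI_n .$$

*Proof.* Let $\pi$ be the law of $(X,Y)$, and let $\nu\ll\pi$ be a probability measure. Apply (2.2) to
$$\varphi=(\mathrm d\nu_X/\mathrm d\pi_X)^{1/(1+\eta)}\qquad\text{and}\qquad\psi=(\mathrm d\nu_Y/\mathrm d\pi_Y)^{1/(1+\eta)}.$$
We obtain $\mathbb E_\pi[\varphi\psi]\le1$. Jensen's inequality then gives $\mathbb E_\nu\log(\varphi\psi)\le D(\nu\|\pi)$. Equivalently,
$$D(\nu_X\|\pi_X)+D(\nu_Y\|\pi_Y)\le(1+\eta)\,D(\nu\|\pi).$$
Take $\nu$ to be the conditional law given $Z_n$, and average:
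$$I(Z_n;X)+I(Z_n;Y)\le(1+\eta)\,I(Z_n;X,Y).$$
By the chain rule, the left-hand side equals $\sum_{i\le n}(I_i+J_i)$. Given the speaker and the transcript, a message is independent of the listener. Hence $I(Z_n;X,Y)=\sum_{i\le n}I_i$. We conclude that $\sum_{i\le n}J_i\le\eta\sum_{i\le n}I_i$ for each $n$. Multiply by $\lambda_n-\lambda_{n+1}$, with the convention $\lambda_{N+1}=0$, and sum over $n$. ∎

### 5.4. The greedy conversation

In this subsection, $U$ and $U^*$ may be any functions that are bounded on bounded sets. Fix an even integer $N\ge2$, a tolerance $\zeta>0$, and prices $\lambda_n=2^{-n}\lambda_0$, where $\lambda_0>0$.

Suppose that $n\le N$ is odd. Condition on a value of $Z_{n-1}$, which determines $(a_{n-1},b_{n-1})$. Any finitely valued message $W$ generated from $X$ produces an increment $\xi=\mathbb E[f(X)\,|\,Z_{n-1},W]-f_{n-1}$. Define the *profit* of this message to be
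$$U(a_{n-1},b_{n-1})-\mathbb E\,U(a_{n-1},b_{n-1}+\xi)-\lambda_n\,I(W;X),$$
computed under the conditional law. The supremum of the profit is finite because $\xi$ is uniformly bounded. It is nonnegative because a constant message has profit zero. For each value of $Z_{n-1}$, choose $W_n$ with profit within $\zeta$ of the supremum.

For even $n\le N$, choose $W_n$ in the same way, using $Y$, $g$, and $U^*$. The conversation ends with the message $W_{N+1}=X$. Note that $J_{N+1}\le H$.

**Lemma 5.2 (Greedy conversation: Properties).** *For odd $n\le N$,*
$$\mathbb E\big[U(a_{n-1},b_{n-1})-U(a_n,b_n)\big]\ge\lambda_nI_n-\zeta, \tag{5.1}$$
$$\mathbb E\big[U(a_n,b_n)-U(a_n,b_n+\Delta f_{n+1})\big]\le\lambda_nJ_{n+1}+\zeta. \tag{5.2}$$
*For even $n\le N$, the same bounds hold with $U^*,a^*,b^*,g$. In addition,*
$$\mathbb E\|\Delta g_1\|^2\le2\|g\|_\infty^2\,J_1. \tag{5.3}$$

*Proof.* The profit of $W_n$ is at least $-\zeta$. Average over $Z_{n-1}$ to get (5.1).

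For (5.2), generate $W'$ from $(X,Z_n)$ and fresh randomness, using the conditional law of $W_{n+1}$ given $(X,Z_n)$. Then $(X,Z_n,W')$ has the same law as $(X,Z_n,W_{n+1})$. This has two consequences. First, $I(W';X\,|\,Z_n)=J_{n+1}$. Second, given $Z_n$, the vector $\mathbb E[f(X)\,|\,Z_n,W']-f_n$ has the same law as $\Delta f_{n+1}$.

The pair $(W_n,W')$ is an admissible message at turn $n$. By the chain rule, its expected profit minus the expected profit of $W_n$ equals
$$\mathbb E\big[U(a_n,b_n)-U(a_n,b_n+\Delta f_{n+1})\big]-\lambda_nJ_{n+1}.$$
The choice of $W_n$ ensures that this difference is at most $\zeta$. The argument for even $n$ is identical.

Last, $\|\Delta g_1\|$ is at most $\|g\|_\infty$ times the $\ell_1$ distance between the law of $Y$ and its conditional law given $W_1$. Pinsker's inequality gives (5.3). ∎

### 5.5. The score does not increase

When $\eta>1/2$, Theorem 3.1 follows from the Cauchy–Schwarz inequality. Otherwise, set $k=\lfloor1/(2\eta)\rfloor$, so that
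$$2k\eta\le1\qquad\text{and}\qquad k\ge1/(4\eta).$$
Run the greedy conversation with the functions $U,U^*$ from Lemma 4.2 and with $\lambda_0=4\delta^2\|g\|_\infty^2$. The scores of the players at time $n$ are $U(a_n,b_n)$ and $U^*(a_n^*,b_n^*)$. By (4.1), both start at zero.

At turn $n\le N$, the expected score of the speaker falls by at least $\lambda_nI_n-\zeta$, owing to (5.1).

At turn $n\le N+1$, the expected score of the listener rises by at most $k(\lambda_{n-1}J_n+\zeta)$. For $n\ge2$, apply (4.2) conditionally on $Z_{n-1}$, and then use (5.2) at turn $n-1$. For $n=1$, the bounds (4.2), (4.1), and (5.3) give
$$\mathbb E\,U^*(\Delta g_1,0)\le-k\,\mathbb E\,U^*(0,\Delta g_1)\le2k\delta^2\,\mathbb E\|\Delta g_1\|^2\le k\lambda_0J_1 .$$

Add these estimates, stopping the first score at time $N$ and the second at time $N+1$. Since $\lambda_{n-1}=2\lambda_n$,
$$\mathbb E\big[U(a_N,b_N)+U^*(a^*_{N+1},b^*_{N+1})\big]\le-\sum_{n=1}^N\lambda_nI_n+2k\sum_{n=1}^N\lambda_nJ_n+r,$$
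where $r=k\lambda_NH+(k+1)(N+1)\zeta$. Lemma 5.1 and the relation $2k\eta\le1$ show that the right-hand side is at most $r$. We can make $r$ arbitrarily small by choosing $N$ large and then $\zeta$ small.

The vectors $b_N$ and $b^*_{N+1}$ are transforms of $f_N$ and $g_{N+1}$ with coefficients in $\{0,1\}$. Thus, their $L_2$ norms are at most $\beta$. The lower bound in (4.1) now yields
$$\|a_N\|_2^2+\|a^*_{N+1}\|_2^2\le4\delta^2\beta^2+r. \tag{5.4}$$

### 5.6. Endgame

The last message reveals $X$, so $f_{N+1}=f(X)$. Martingale increments at different times are orthogonal under the duality pairing. Grouping the even and the odd times, we find that
$$\mathbb E\langle f(X),g(Y)\rangle=\sum_{n=1}^{N+1}\mathbb E\langle\Delta f_n,\Delta g_n\rangle=\mathbb E\langle a_N,g(Y)\rangle+\mathbb E\langle f(X),a^*_{N+1}\rangle .$$
Use (5.4), and let $r\to0$:
$$\big|\mathbb E\langle f(X),g(Y)\rangle\big|\le2\sqrt2\,\delta\beta=2\sqrt2\,\kappa\beta^3k^{-1/q}.$$
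Finally, $k^{-1/q}\le(4\eta)^{1/q}\le2\eta^{1/q}$ and $4\sqrt2<6$. Theorem 3.1 is proved. ∎

## 6. From decorrelation to Poincaré inequalities

### 6.1. Ergodicity

*Proof of Corollary 3.2.* We may assume that $f$ is centered. The norm $\|P_tf\|_2$ is the supremum of $\mathbb E\langle f(X_0),g(X_t)\rangle$ over the unit ball of $L_2(\mu;\mathcal B^*)$. Centering $g$ leaves this pairing unchanged and at most doubles the norm of $g$. Fact 2.1 and Theorem 3.1 give the first claim.

The operator $P_t-\mathbb E_\mu$ has norm at most $2$ on $L_1(\mu;\mathcal B)$ and on $L_\infty(\mu;\mathcal B)$. Interpolate with the $L_2$ bound to obtain (3.1). ∎

### 6.2. Displacement of the process

**Lemma 6.1 (Markov type [NPSS06]).** *Assume (2.5). For $t>0$, $m\in\mathbb N$, and $s=t/(2m)$,*
$$\mathbb E\|f(X_t)-f(X_0)\|^p\le\frac{(4\tau)^p\,t}{2s}\,\mathbb E\|f(X_s)-f(X_0)\|^p .$$

*Proof.* Abbreviate $x_j=X_{js}$. With sums over odd $j<2m$,
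$$f(x_{2m})-f(x_0)=\sum_j\big[f(x_{j+1})-P_sf(x_j)\big]-\sum_j\big[f(x_{j-1})-P_sf(x_j)\big].$$
The first sum consists of $m$ martingale differences. By reversibility, so does the second when it is read backward. Each term has $L_p$ norm at most $2\|f(X_s)-f(X_0)\|_p$. Apply (2.5) to both sums. ∎

Set $t=K\mathsf c$. The bound (3.1), the triangle inequality, and Jensen's inequality imply that
$$\|f-\mathbb E_\mu f\|_p\le2\|f-P_tf\|_p\le2\|f(X_t)-f(X_0)\|_p .$$
Invoke Lemma 6.1, and let $m\to\infty$:
$$\mathbb E_\mu\|f-\mathbb E_\mu f\|^p\le C(\mathcal B,p)\,\mathsf c\cdot\limsup_{s\downarrow0}\frac1s\,\mathbb E\|f(X_s)-f(X_0)\|^p. \tag{6.1}$$

*Proof of Corollary 3.3 and Theorem 1.1.* For a finite chain, the limit in (6.1) equals $\sum_{x\ne y}\mu(x)Q(x,y)\|f(x)-f(y)\|^p$. This proves the corollary.

For the theorem, use the reversible rates $Q(\sigma,\sigma^i)=\frac12\big(1+\mu(\sigma^i)/\mu(\sigma)\big)$. Then $2\mathcal E(h)=\sum_i\mathbb E_\mu(h(\sigma)-h(\sigma^i))^2$, so (2.1) holds. The sum in Corollary 3.3 becomes $\sum_i\mathbb E_\mu\|f(\sigma)-f(\sigma^i)\|^p$. ∎

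*Proof of Corollary 3.4.* Suppose first that $\mu$ has a smooth positive density $\rho$ and that $f\in C_c^\infty$ takes values in a finite-dimensional subspace. The stationary diffusion
$$\mathrm dX_t=\nabla\log\rho(X_t)\,\mathrm dt+\sqrt2\,\mathrm dB_t$$
is reversible, with Dirichlet form $\mathbb E_\mu|\nabla h|^2$; see [BGL14]. Itô's formula and the Itô isometry show that
$$f(X_s)-f(X_0)=\sqrt2\sum_iB_s^i\,\partial_if(X_0)+o(\sqrt s)\quad\text{in }L_2 .$$
Hence, the limit in (6.1) equals $2v_f$ when $p=2$.

For general $\mu$, apply this case to the convolution of $\mu$ with $N(0,\theta\,\mathrm{Id})$. By tensorization, the convolution has log-Sobolev constant at most $\mathsf c+\theta$. Let $\theta\downarrow0$.

The measure $\mu$ has finite second moments, so cutoff and mollification extend the inequality to Lipschitz $C^1$ functions. For the tail bound, apply Herbst's inequality [BGL14, Sec. 5.4] to the $L$-Lipschitz real function $\|f-\mathbb E_\mu f\|$. ∎

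## 7. Extension to uniformly convex spaces

We prove Theorem 3.5 by running the same conversation with a different score. In this section, the positive constants $c_0$ and $C$ depend only on $\mathcal B$. Set $(X,Y)=(X_0,X_t)$, $\eta=\mathrm e^{-t/\mathsf c}\le1/2$, and $H=\log|\Omega|$.

Both $\mathcal B$ and $\mathcal B^*$ are superreflexive. By Pisier's renorming theorem [Pis75], there is an exponent $q\ge2$ for which each space has an equivalent norm $|\cdot|$ with
$$\mathbb E|x+\xi|^q\ge|x|^q+c_0\,\mathbb E\|\xi\|^q\quad\text{for all }x\text{ and all centered }\xi. \tag{7.1}$$

### 7.1. Bounded functions

Assume that $f$ and $g$ are centered and bounded by $1$. Run the greedy conversation with $\lambda_0=2c_0$, where each player uses the score $(a,b)\mapsto-|a+b|^q$.

Let $\ell_n$ be the increment of the listener's martingale at turn $n$. Then
$$c_0\,\mathbb E\|\ell_n\|^q\le\lambda_{n-1}J_n+\zeta\quad\text{for }1\le n\le N+1 .$$
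For $n\ge2$, this follows from (5.2) and (7.1). For $n=1$, it follows from (5.3) because $\|\ell_1\|\le1$.

The sequences $\mathbb E|f_n|^q$ and $\mathbb E|g_n|^q$ are nondecreasing and bounded by $C$. Thus, (5.1) gives $\sum_{n\le N}\lambda_nI_n\le C+N\zeta$. Choose an even $N\le C\log((2+H)/\eta)$ with $\lambda_NH\le\eta$, and take $\zeta$ small. Lemma 5.1 yields
$$\sum_{n=1}^{N+1}\mathbb E\|\ell_n\|^q\le C\eta .$$
The increments of the speaker's martingale have norm at most $2$. Expanding as in Section 5.6, we obtain
$$\big|\mathbb E\langle f(X),g(Y)\rangle\big|\le2\sum_{n=1}^{N+1}\mathbb E\|\ell_n\|\le C\,\eta^{1/q}\log\frac{2+H}\eta. \tag{7.2}$$

### 7.2. Truncation

Write $\operatorname{Cov}(f,g)=\mathbb E\langle f(X),g(Y)\rangle-\langle\mathbb E_\mu f,\mathbb E_\mu g\rangle$. Property (2.2) implies that
$$|\operatorname{Cov}(f,g)|\le2\|f\|_{3/2}\|g\|_{3/2}.$$
Suppose that $\|f\|_2\le1$ and $\|g\|_2\le1$. Split each function according to whether its norm exceeds $T=16^3$. The large parts have $L_{3/2}$ norm at most $T^{-1/3}=1/16$. After centering, the small parts are bounded by $2T$, so (7.2) applies to them. Therefore,
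$$|\operatorname{Cov}(f,g)|\le\frac14+C\,\eta^{1/q}\log\frac{2+H}\eta .$$
The right-hand side is at most $1/2$ once $t\ge C\mathsf c\log\log\log(100|\Omega|)$. Take the supremum over $g$ to complete the proof of Theorem 3.5. ∎
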